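# A Rolle inequality for plane curves, and Grassmann convexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Saldanha, Shapiro and Shapiro proved that the Wronskian of $2$, or of $n-2$, independent solutions of a disconjugate equation of order $n$ has at most $2(n-2)$ zeros. We deduce this from one elementary inequality comparing a plane curve with its derivative. In a supplement, a different method gives the conjectured bound $k(n-k)$ for every $k$.

## 1. Introduction

An equation $y^{(n)}+p_1y^{(n-1)}+\dots+p_ny=0$ with continuous real coefficients is *disconjugate* on an interval $I$ if every nonzero solution has at most $n-1$ zeros in $I$, counted with multiplicity. Write $W(y_1,\dots,y_k)=\det(y_i^{(j-1)})$ for the Wronskian. A zero $t_0$ of $W$ has multiplicity $m$ if $W(t)\sim c(t-t_0)^m$ with $c\ne0$. Formula (5) below shows that such an $m$ always exists for independent solutions.

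**Theorem A** ([SSS1, Theorem 1]). *Let $n\ge3$ and $k\in\{2,n-2\}$. The Wronskian of $k$ linearly independent solutions of an equation of order $n$, disconjugate on $I$, has at most $2(n-2)$ zeros in $I$, counted with multiplicity.*

**Previous results.** The Grassmann convexity conjecture of B. and M. Shapiro [SS] predicts the bound $k(n-k)$ for all $0<k<n$. They proved it for $k=2$, $n=4$. Saldanha, Shapiro and Shapiro [SSS1] proved Theorem A and showed that $k(n-k)$ is attained. In [SSS2] they used Theorem A as the base of an induction giving the bound $2^{3-k}(n-k+1)^{2k-3}$ for $k>2$.

The only earlier proof of Theorem A that I know is that of [SSS1]. It encodes a moving configuration of $n$ plane vectors by a cyclic word and assigns a rank to each word. It then checks, for ten types of collision, that the rank does not increase.

**What is new.** Sections 2 and 3 give a complete proof of Theorem A using only calculus and linear algebra. I borrow the shape of the rank formula from [SSS1], but apply it to the whole trajectory of one vector instead of to $n$ vectors at one instant. The resulting quantity drops by at most $2$ under differentiation (Lemma 2), so the theorem follows as in the usual proof by Rolle's theorem for $k=1$. Cyclic words, the classification of collisions and total positivity are not needed.

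Section 4 is a supplement and plays no part in that proof. It uses less elementary tools to prove the full conjecture, which to my knowledge was open.

**Theorem B.** *For every $0<k<n$, the same statement holds with the bound $k(n-k)$.*

## 2. The Rolle inequality

Let $f$ be a real-analytic function on a compact interval $J$. Its *turning points* are the interior points where $f'$ changes sign. They cut $J$ into finitely many closed intervals, called *laps*. Put

$$R(f,J)=\#\{\text{turning points}\}+2\sum_{\text{laps }[c,d]}\big\lfloor\,|f(d)-f(c)|\,\big\rfloor .$$

This is unchanged when $f$ is replaced by $\pm f+\text{const}$. Since $\lfloor x+y\rfloor\ge\lfloor x\rfloor+\lfloor y\rfloor$, every subdivision of $J$ into intervals $J_i$ satisfies

$$R(f,J)\ge\sum_i R(f,J_i).\tag{1}$$

**Lemma 1.** *Let $f$ be nonconstant and let $f(d)-f(c)\ge h$, where $h$ is an integer. If $f$ is decreasing near $q$ of the two endpoints of $[c,d]$, then $R(f,[c,d])\ge 2h+q$.*

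*Proof.* Take $q$ to be the exact number of such endpoints. Let $P$ be the number of increasing laps, and let $H$ be the sum of the integer parts in the definition of $R$. Increasing and decreasing laps alternate, so there are $2P-2+q$ turning points. Also $h\le f(d)-f(c)<H+P$, even if $P=0$. Hence $H+P\ge h+1$, and $R=2(H+P)-2+q\ge2h+q$. ∎

For a real-analytic curve $z:[a,b]\to\mathbb C\setminus\{0\}$, choose a continuous argument and put

$$R(z)=R\big(\tfrac1\pi\arg z,\,[a,b]\big).$$

Thus each reversal of the direction of rotation counts $1$, and each complete half-turn within a lap counts $2$.

**Lemma 2.** *If $z$ and $z'$ never vanish, then $R(z)\le R(z')+2$.*

*Proof.* If $z$ runs along a straight segment, then $R(z)=0$. Otherwise $\theta=\frac1\pi\arg z$ and $\varphi=\frac1\pi\arg z'$ are both nonconstant. With $\alpha=\varphi-\theta$ we have

$$\pi\theta'=\operatorname{Im}(z'/z)=|z'/z|\,\sin\pi\alpha.\tag{2}$$

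At a turning point of $\theta$ the number $z'/z$ is real. Call the point *outward* if this number is positive and *inward* if it is negative. Call an endpoint of a lap of $\theta$

- *wide* if it is an outward left endpoint or an inward right endpoint;
- *narrow* if it is an inward left endpoint or an outward right endpoint.

The points $a$ and $b$ are neither. Each turning point is wide for one of its two laps and narrow for the other.

Let $[c,d]$ be a lap of $\theta$ with $p$ wide and $q$ narrow endpoints, and let $h=\lfloor|\theta(d)-\theta(c)|\rfloor$. We claim that

$$R(\varphi,[c,d])\ge 2h-2+2p+q.\tag{3}$$

Conjugating $z$ changes nothing in (3), so assume that $\theta$ increases on $[c,d]$. By (2), after adding an even integer to $\varphi$, we have $0\le\alpha\le1$ on $[c,d]$. Then $\alpha=0$ at an outward endpoint and $\alpha=1$ at an inward one. Therefore

$$\varphi(d)-\varphi(c)\ \ge\ h-1+\big(1-\alpha(c)\big)+\alpha(d)\ \ge\ h-1+p .$$

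At a narrow endpoint $t_0$, the function $\alpha$ either starts at its maximum $1$ or ends at its minimum $0$. It is analytic, and it is nonconstant by (2). So $\alpha'<0$ at nearby interior points of the lap. By (2), $\theta'$ vanishes at $t_0$ to the same order as $\alpha-\alpha(t_0)$, hence to higher order than $\alpha'$. Thus $\varphi'=\alpha'+\theta'<0$ at these points, and Lemma 1 gives (3).

Let $\theta$ have $T$ turning points, and let $H$ be the sum of the numbers $h$ over its $T+1$ laps. When we sum (3), each turning point contributes $2+1$. By (1),

$$R(z')\ge 2H-2(T+1)+3T=R(z)-2.\qquad∎$$

Identify $\mathbb C$ with $\mathbb R^2$.

**Proposition 3.** *Let $\beta_1,\dots,\beta_{n-1}$ be positive real-analytic functions on $[a,b]$, and let $z_1,\dots,z_n:[a,b]\to\mathbb R^2$ satisfy*

$$z_j'=\beta_jz_{j+1}\quad(j<n),\qquad z_n'=0.\tag{4}$$

*Then $\det(z_1,z_2)$ changes sign at most $2(n-2)$ times.*

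*Proof.* A sufficiently small change of the initial values does not decrease the number of sign changes. A smooth plane curve has zero area. So, by adjusting the constants of integration of $z_n,z_{n-1},\dots,z_1$ in this order, we may assume that no $z_j$ passes through $0$.

The curve $z_{n-1}$ runs along a straight segment, so $R(z_{n-1})=0$. Since $z_j'$ and $z_{j+1}$ have the same argument, Lemma 2 gives $R(z_j)\le R(z_{j+1})+2$. Hence $R(z_1)\le2(n-2)$. The sign changes of $\det(z_1,z_2)$ are exactly the turning points of $\arg z_1$. ∎

## 3. Proof of Theorem A

It remains to replace multiplicities by sign changes and to bring the equation to the form (4).

Any finite set of zeros lies in a compact interval, so let $I=[a,b]$. Call an $n$-dimensional space $U\subset C^n[a,b]$ *disconjugate* if each nonzero member has at most $n-1$ zeros, counted with multiplicity.

Extend a basis of $U$ to $C^n$ functions on $\mathbb R$. Disconjugacy survives a small enlargement of the interval and a $C^n$-small change of the basis. Otherwise we would have a sequence of combinations with unit coefficient vectors and $n$ zeros each. By Rolle's theorem, a subsequence would converge to a nonzero member of $U$ with $n$ zeros in $[a,b]$.

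The next lemma splits off zeros one at a time, as in [EG] and [SSS1, §4].

**Lemma 4.** *Suppose the Wronskian $W$ of $k$ independent members of a disconjugate space has at least $Z$ zeros, counted with multiplicity. Then some disconjugate space of polynomials, of the same dimension, has $k$ members whose Wronskian changes sign at least $Z$ times.*

*Proof.* Enlarge the interval so that the given zeros are interior. Fix $t_0$ and put $x=t-t_0$. Gaussian elimination gives a basis of the span of the $k$ functions with $y_i\sim x^{e_i}$, where $0\le e_1<\dots<e_k<n$. For $j<k$, Taylor's formula gives

$$x^jy_i^{(j)}=\big(e_i(e_i-1)\cdots(e_i-j+1)+o(1)\big)\,x^{e_i}.$$

By Vandermonde's determinant,

$$W(y_1,\dots,y_k)\sim \prod_{i<j}(e_j-e_i)\cdot x^m,\qquad m=\sum_i(e_i-i+1).\tag{5}$$

In particular, the zeros of $W$ are isolated.

Suppose $m>0$, and take the first $i$ with $e_i>i-1$. Let $K$ be a small interval around $t_0$ containing no other zero. Let $\eta$ be a smooth function supported inside $K$ and equal to $1$ near $t_0$. Add $\varepsilon\eta x^{e_i-1}$ to $y_i$, with $\varepsilon\ne0$ small enough to preserve disconjugacy.

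By (5), the multiplicity at $t_0$ becomes $m-1$. The Wronskian is unchanged near the ends of $K$ and outside $K$. By parity, it acquires a sign change in $K\setminus\{t_0\}$.

Do this $m$ times, shrinking $K$ each time, and treat the other given zeros in the same way. This produces at least $Z$ sign changes. They persist when a basis of the space is approximated in $C^n$ by polynomials. ∎

So let $U$ be a disconjugate space of polynomials with basis $y_1,\dots,y_n$. We must bound the number of sign changes of $W(y_1,\dots,y_k)$.

**Pólya's factorization** [P1]. By disconjugacy, members of $U$ can have any prescribed $(n-1)$-jet at $a$. Choose $u_j\in U$ vanishing at $a$ to order exactly $n-j$. Put $\omega_j=W(u_1,\dots,u_j)$ and $\omega_0=1$.

If $\omega_j(t)=0$ for some $t\in(a,b]$, a nonzero combination of $u_1,\dots,u_j$ would have $n-j$ zeros at $a$ and $j$ zeros at $t$. This is impossible. After increasing $a$ slightly and changing the signs of some $u_j$, we may therefore assume that all $\omega_j>0$ on $[a,b]$. Define

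$$L_jy=\frac{W(u_1,\dots,u_{j-1},y)}{\omega_j},\qquad \beta_j=\frac{\omega_{j-1}\omega_{j+1}}{\omega_j^2}>0 .$$

For $j<n$ we have $(L_jy)'=\beta_jL_{j+1}y$. Indeed, both sides are operators of order $j$ that annihilate $u_1,\dots,u_j$, and they have the same leading coefficient. Also, $L_ny$ is constant for $y\in U$.

Hence the columns of the matrix $Y=(L_jy_i)_{i,j=1}^n$ satisfy (4). The leading $k\times k$ minor of $Y$ is $W(y_1,\dots,y_k)/\omega_k$, and $\det Y$ is a nonzero constant.

**The case $k=2$.** Apply Proposition 3 to the first two entries of the columns of $Y$.

**The case $k=n-2$.** We use the usual duality, as in [SSS1]. Differentiating $Y^{-1}Y=1$ shows that the rows $X_j$ of $Y^{-1}$ satisfy $X_1'=0$ and $X_{j+1}'=-\beta_jX_j$. Let $z_j$ consist of the last two entries of $(-1)^jX_{n+1-j}$. Then (4) holds with $\beta_{n-j}$ in place of $\beta_j$. By Jacobi's formula for complementary minors,

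$$\det(z_1,z_2)=\pm\frac{W(y_1,\dots,y_{n-2})}{\omega_{n-2}\det Y}.$$

Proposition 3 applies again. **This completes the proof of Theorem A.** ∎

## 4. Supplement: the bound for all $k$

The case $k=1$ is the definition of disconjugacy. Let $2\le k<n$ and $N=k(n-k)$. Let $G$ be the Grassmannian of $k$-planes in $\mathbb C^n$, which has dimension $N$. We use Lemma 4, basic intersection theory, the Brouwer degree, and two classical facts.

- **Schubert** (see [F, §14.7]). The degree $d$ of $G$ in its Plücker embedding is the number of standard Young tableaux of the $k\times(n-k)$ rectangle.
- **Sturm** (see [P2], [A]). Under the heat flow $f\mapsto e^{s\partial^2}f$, $s\ge0$, the number of sign changes per period of a piecewise continuous periodic function does not increase.

A *system* is a smooth map $u:\mathbb R\to\mathbb R^n$ with nowhere vanishing Wronskian such that

$$u(t+2\pi)=(-1)^{n-1}u(t).\tag{6}$$

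We give systems the $C^\infty$ topology and count zeros modulo $2\pi$. Each $V\in G$ gives a space of complex combinations of $u_1,\dots,u_n$. Its Wronskian $W_V$ is linear in the Plücker coordinates of $V$, and it has finitely many zeros by (5).

A *divisor* $D$ is a finite multiset of points of $\mathbb R/2\pi\mathbb Z$. Let $X_D$ be the set of $V\in G$ for which $W_V$ vanishes on $D$, with at least the prescribed multiplicities. It is cut out of $G$ by $\deg D$ linear equations. Written as divided differences, these equations locally depend continuously on $(u,D)$, even when points collide.

Consider two properties of a system:

- **(Bound)** $X_D=\emptyset$ whenever $\deg D=N+1$.
- **(Real)** For a dense set of divisors $D$ of degree $N$, every point of $X_D$ is real.

The *trigonometric system* is the sine and cosine basis of the space $\mathcal T$ of real functions with frequencies $-\frac{n-1}2,-\frac{n-3}2,\dots,\frac{n-1}2$. It satisfies (Bound), because $W_V$ has frequencies among $-\frac N2,-\frac N2+1,\dots,\frac N2$. We shall propagate the two properties together along a path of systems.

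**Lemma 5.** *If a system is a limit of systems satisfying (Bound) and (Real), then it satisfies (Bound).*

*Proof.* Call $D$ *excessive* if $X_D\ne\emptyset$ and $\dim X_D>N-\deg D$. Suppose (Bound) fails, and take an excessive $D$ of least degree. Then $\deg D\le N+1$.

If $D$ were a single point with multiplicity $m$, then by (5) $X_D$ would be a union of Schubert cells of codimension at least $m$. So $D$ contains distinct points $p$ and $q$. By minimality, $D-p$ and $D-q$ are not excessive.

If $\deg D\le N$, choose $t\notin D$ such that the hyperplane $W_V(t)=0$ contains no component of $X_{D-p}$ or $X_{D-q}$. This excludes only finitely many $t$. Then $D+t-p$ and $D+t-q$ are not excessive. But $D+t$ is excessive, since a hyperplane section of a projective variety of positive dimension is nonempty and has codimension at most one.

Repeating this step, we may assume that $\deg D=N+1$, that $X_D$ contains a point $V$, and that $X_{D-p}$ and $X_{D-q}$ are finite.

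For the approximating systems choose divisors $D_\nu\to D-p$ as in (Real). An isolated solution of $N$ holomorphic equations in $N$ unknowns persists under perturbation. So there are solutions $V_\nu\to V$ of the perturbed problems, and they are real. By (Bound), the zeros of their Wronskians are exactly $D_\nu$.

Hence $V$ is real. Comparing signs on the two sides of $p$ gives $\operatorname{ord}_pW_V\equiv D(p)-1\pmod2$, where $D(p)$ is the multiplicity of $p$ in $D$. The same argument with $D-q$ gives $\operatorname{ord}_pW_V\equiv D(p)\pmod 2$, a contradiction. ∎

For the trigonometric system, (Real) is the theorem of Mukhin, Tarasov and Varchenko [MTV]. The next proof adapts the twisted degree used by Levinson and Purbhoo [LP] to reprove that theorem. Here the twist is defined topologically, so that it makes sense for other systems. The untwisted signs go back to Eremenko and Gabrielov [EG].

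**Lemma 6.** *Let $u^s$, $0\le s\le1$, be a path of systems satisfying (Bound), with $u^0$ trigonometric. Then $u^1$ satisfies (Real).*

*Proof.* **Step 1: a twisted degree.** Change bases continuously so that the $(n-1)$-jet of $u^s$ at $\pi$ is independent of $s$. The real $V$ with $W_V(\pi)\ne0$ then form a fixed cell $C\cong\mathbb R^N$.

Let $\mathcal H\subset[0,1]\times C$ be the set where $W_V$ has $N$ distinct zeros in $(-\pi,\pi)$. By (Bound), a Wronskian with $N$ distinct zeros has only simple zeros and no further ones. Hence $\mathcal H$ is open. By the same fact and compactness of the real Grassmannian, the map

$$\mathcal H\to[0,1]\times\{-\pi<t_1<\dots<t_N<\pi\},\qquad (s,V)\mapsto(s,\text{zeros of }W_V),$$

is proper.

For $V\in C$, let $v$ be the column of basis functions whose Wronski matrix at $\pi$ is the identity. Consider the path of $k\times(k-1)$ matrices

$$M(t)=(v,v',\dots,v^{(k-2)}),\qquad-\pi\le t\le\pi .$$

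Its endpoints are independent of $(s,V)$. Since $W_V=\det(M,v^{(k-1)})$ and $W_V'=\det(M,v^{(k)})$, the matrix $M$ can lose rank only at a multiple zero of $W_V$.

The space of matrices of rank $k-1$ is homotopy equivalent to $SO(k)$, so it has a unique connected double cover. Lift $M$ from a fixed initial point. The two possible endpoints define a locally constant function $\chi:\mathcal H\to\{\pm1\}$.

For fixed $s$, count the preimages of a regular value with weight $\chi$ times the local degree. By properness and homotopy invariance, the total is independent of the value and of $s$. We show below that it is $\pm d$ for $s=0$.

Granting this, Sard's theorem gives at least $d$ real points in $X_D$ for $s=1$ and almost every $D$ of degree $N$. By (Bound), $X_D$ misses a hyperplane, so it is finite. By Bézout's theorem it has at most $d$ points. This proves (Real).

**Step 2: one fibre for $s=0$.** Put $x=\tan(t/2)$ and divide by $\cos^{n-1}(t/2)$. Then $\mathcal T$ becomes the space $\mathbb R[x]_{<n}$ of polynomials of degree less than $n$. The cell $C$ consists of the subspaces having a basis of degrees $n-k,\dots,n-1$.

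Let $w=w_1\dots w_N$ be a word containing each of $1,\dots,k$ exactly $n-k$ times. Start with $e=(0,1,\dots,k-1)$, and at step $m$ increase $e_{w_m}$ by one. Call $w$ *admissible* if $e$ stays strictly increasing. Admissible words correspond to standard tableaux, that is, to linear extensions of the rectangular poset. So there are $d$ of them, and any two are connected through admissible words by swaps of adjacent distinct letters.

For admissible $w$ and $0<r_1<\dots<r_N$, let $V_w(r)\in C$ be spanned by

$$f_i=x^{i-1}\prod_{m:\,w_m=i}(x-r_m),\qquad i=1,\dots,k.$$

Here $f_i$ is the only monic member of $V_w(r)$ of its degree that is divisible by $x^{i-1}$. Thus $V_w(r)$ determines $w$.

Put $q_l=r_l/r_{l+1}$, fix $m$, and substitute $x=r_m\tau$. Up to constant factors, the $f_i$ are polynomials in $(\tau,q)$. At $q=0$ they become $\tau^{e_i}$ for $i\ne w_m$ and $\tau^{e_i}(\tau-1)$ for $i=w_m$, where $e$ is taken just before step $m$. Their Wronskian is $\tau^{m-1}(A\tau-B)$, where $A,B>0$ are Vandermonde products.

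So for small $q$ the Wronskian of $V_w(r)$ has simple zeros $x_m=r_m\kappa_m(q)$, with $\kappa_m$ positive and analytic near $q=0$. The map $\log r\mapsto\log x$ therefore differs from a translation by $O(\max q_l)$, together with its first derivatives.

Fix a small $\delta>0$. On the connected region $\Omega=\{r:\text{all }q_l<\delta\}$, the map $r\mapsto(x_1,\dots,x_N)$ has positive Jacobian. Its image contains every positive tuple with sufficiently small ratios $x_m/x_{m+1}$. Over such a tuple we have found $d$ distinct points, one for each $w$. By Bézout's theorem they form the whole fibre.

**Step 3: a swap changes the local degree.** The map from $r$ to the coefficients of $(f_1,\dots,f_k)$ has Jacobian of sign $\pm(-1)^{\operatorname{inv}w}$, with $\pm$ independent of $w$. Here $\operatorname{inv}w$ counts inversions. Indeed, sorting the $r_m$ by their letters makes the Jacobian matrix block diagonal, with Vandermonde determinants.

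The coordinates on $C$ are the coefficients of the reduced echelon basis, obtained by reducing $f_i$ modulo the span of $f_1,\dots,f_{i-1}$. The Jacobian matrix of this reduction is block triangular. Its $i$th diagonal block is the reduction map $x^{i-1}\mathbb R[x]_{<n-k}\to\mathbb R[x]_{<n-k}$.

This block is injective as long as each $f_j$ has order exactly $j-1$ at $0$. So the Jacobian has constant sign on the convex set where the coefficient of $x^{j-1}$ in each $f_j$ has sign $(-1)^{n-k}$. That set contains all our bases. Hence the local degree at $V_w(r)$ is $\pm(-1)^{\operatorname{inv}w}$, with $\pm$ independent of $w$.

**Step 4: a swap changes $\chi$.** The value $\chi(V_w(r))$ is constant on $\Omega$. Suppose two admissible words differ by swapping the letters $i,j$ in positions $m,m+1$. Give $f_i$ and $f_j$ the corresponding roots $\rho$ and $1$, and let $\rho$ run from $\delta/2$ to $2/\delta$. Let the earlier roots tend to $0$ and the later ones to $\infty$, with their successive ratios tending to $0$. We get a path in $C$ joining the two families.

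Up to constant factors, the basis along this path tends to

$$x^{e_l}\ \ (l\ne i,j),\qquad x^{e_i}(x-\rho),\qquad x^{e_j}(x-1).$$

The limiting Wronskian is $x^{m-1}$ times a quadratic with nonzero leading and constant coefficients. So two zeros stay in a compact subset of $\mathbb C\setminus\{0\}$. As in Step 2, the other $N-2$ zeros are simple and tend to $0$ or $\infty$. Thus $M$ can lose rank only for $x$ in a fixed compact set avoiding $0$.

For $x\ne0$, multiplication by invertible matrices turns $M$ into $(f,\vartheta f,\dots,\vartheta^{k-2}f)$, where $\vartheta=x\,d/dx$. Replace the last column by $P(\vartheta)f$, where $P(\xi)=\prod_{l\ne i,j}(\xi-e_l)$. In the limit, the rows $l\ne i,j$ consist of an invertible square block followed by a zero column. So the rank drops exactly when the other two entries of the last column vanish:

$$P(e_i+1)\,x=P(e_i)\,\rho,\qquad P(e_j+1)\,x=P(e_j).$$

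Since both words are admissible, $P$ has no root in $[e_i,e_i+1]$ or $[e_j,e_j+1]$. These equations therefore have exactly one solution $(x,\rho)$. It is positive and nondegenerate, and $\delta/2<\rho<2/\delta$ if $\delta$ was chosen small enough.

Near the limit, the homotopy of paths $M$ therefore meets the matrices of smaller rank exactly once. It crosses the rank $k-2$ stratum transversally. A small loop around that stratum rotates the last column through a full turn modulo the others, so it does not lift to a loop in the double cover. Hence $\chi$ changes sign.

By Steps 3 and 4, all $d$ points of the fibre have the same weight. ∎

*Proof of Theorem B.* By Lemma 4, it suffices to bound sign changes for a disconjugate space $U$ of polynomials on $[a,b]$. We may assume $[a,b]\subset(-\pi,\pi)$. Extend each $f\in U$ by zero to $[-\pi,\pi]$, and then to $\mathbb R$ by (6). A nonzero $f$ has at most $n$ sign changes per period. Their number is congruent to $n-1$ modulo $2$, so it is at most $n-1$.

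For $s>0$, the nonzero analytic function $e^{s\partial^2}f$ has no zero $t_0$ of order $m\ge n$. Otherwise

$$\varepsilon^{-m}\big(e^{(s-\varepsilon^2)\partial^2}f\big)(t_0+\varepsilon x)\longrightarrow c\,e^{-\partial^2}x^m\qquad(\varepsilon\to0,\ c\neq0).$$

The limit is a rescaled Hermite polynomial with $m$ simple real zeros. This contradicts Sturm's theorem, applied with period $4\pi$. Hence any basis of $e^{s\partial^2}U$ is a system.

No nonzero $f\in U$ is orthogonal to $\mathcal T$. Indeed, as in the classical Sturm–Hurwitz argument, the product $\prod\sin\frac{t-t_l}2$ over the sign changes of $f$ lies in $\mathcal T$ and has the sign pattern of $\pm f$.

We can therefore choose a basis $u_j$ of $U$ whose orthogonal projections to $\mathcal T$ form the trigonometric system, with frequencies $\lambda_j$. Put $u_j^s=e^{\lambda_j^2s}e^{s\partial^2}u_j$. The higher frequencies decay, so this is a path of systems for $0<s\le\infty$, with $u^\infty$ trigonometric.

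The set of $s\in(0,\infty]$ for which (Bound) fails is closed, by compactness of $G$ and of the circle. Suppose it is nonempty, and let $s_0<\infty$ be its largest element. By Lemma 6, both properties hold for $s>s_0$. Lemma 5 then gives (Bound) at $s_0$, a contradiction.

So (Bound) holds for all $s>0$. As $s\to0$, the functions $u_j^s$ converge to $u_j$ with all derivatives, locally uniformly on $(a,b)$. Sign changes persist under such approximation. Hence no Wronskian of $k$ members of $U$ changes sign more than $N$ times. ∎

## References

- [A] S. Angenent, *The zero set of a solution of a parabolic equation*, J. Reine Angew. Math. 390 (1988), 79–96.
- [EG] A. Eremenko, A. Gabrielov, *Degrees of real Wronski maps*, Discrete Comput. Geom. 28 (2002), 331–347.
- [F] W. Fulton, *Intersection Theory*, Springer, 1984.
- [LP] J. Levinson, K. Purbhoo, *A topological proof of the Shapiro–Shapiro conjecture*, Invent. Math. 226 (2021), 521–578.
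- [MTV] E. Mukhin, V. Tarasov, A. Varchenko, *The B. and M. Shapiro conjecture in real algebraic geometry and the Bethe ansatz*, Ann. of Math. 170 (2009), 863–881.
- [P1] G. Pólya, *On the mean-value theorem corresponding to a given linear homogeneous differential equation*, Trans. Amer. Math. Soc. 24 (1922), 312–324.
- [P2] G. Pólya, *Qualitatives über Wärmeausgleich*, Z. Angew. Math. Mech. 13 (1933), 125–128.
- [SS] B. Shapiro, M. Shapiro, *Projective convexity in $\mathbb P^3$ implies Grassmann convexity*, Internat. J. Math. 11 (2000), 579–588.
- [SSS1] N. Saldanha, B. Shapiro, M. Shapiro, *Grassmann convexity and multiplicative Sturm theory, revisited*, arXiv:1902.09741.
- [SSS2] N. Saldanha, B. Shapiro, M. Shapiro, *Finiteness of rank for Grassmann convexity*, C. R. Math. 361 (2023), 445–451.
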